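\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\SC}{\mathrm{Sc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\ab}{\operatorname{abs}}

\title{Sparse Factors of the Laplacian Pseudoinverse in Weighted Networks:\\ Polylogarithmically Many Entries per Vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

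\begin{document}
\maketitle

\begin{abstract}
The pseudoinverse $L^\dag$ of a graph Laplacian governs effective resistances, electrical flows and Gaussian fields on a network, but it is dense even when the network is sparse. A classical remedy is a factorized sparse approximate inverse, that is, a sparse matrix $Z$ with $Z^\top Z\approx L^\dag$. Such factors are known to exist for meshes of bounded dimension. For general graphs, the known approximations of nearly linear size need logarithmically many sparse factors or triangular solves, or else are accurate only on vectors fixed in advance.

We prove that two sparse factors always suffice. For every connected $n$-vertex graph with weights in $[1,U]$, there is a matrix $Z$ with $\mathrm{poly}(\log(nU)/\eps)$ nonzero entries in every column such that $\|Zd\|^2$ is an $\eps$-approximation of $d^\top L^\dag d$ for all demands $d$ at once. It can be found in randomized polynomial time. A single sparse matrix cannot achieve this, even on a path. As consequences, we obtain vertex labels of polylogarithmic size that determine an approximate Schur complement onto any terminal set of any size, and a Laplacian solver that follows changes of the right-hand side in polylogarithmic worst-case time.
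\end{abstract}

\section{Introduction}

Many quantities attached to a weighted network are quadratic forms in the pseudoinverse $L^\dag$ of its Laplacian. Examples are effective resistances, commute times, the energy of an electrical flow, and the variances of the Gaussian free field. Storing $L^\dag$ takes quadratic space, so compact approximations of it are needed throughout numerical analysis and graph algorithms.

The most direct such approximation is a sparse matrix $Z$ with $Z^\top Z\approx L^\dag$. Factors of this kind have been used as preconditioners since the 1990s~\cite{KY93,BMT96}, because applying them takes only two sparse matrix-vector products. If every column of $Z$ is sparse, the representation is also local: a demand on a few vertices involves only a few entries of $Z$. However, the standard constructions have no guarantee on general graphs. To our knowledge, it has been open whether every graph has a factor of nearly linear size, even if a polylogarithmic distortion is allowed.

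In this paper we show that every graph has one, with distortion arbitrarily close to $1$ and with every column sparse.

A related method is that of Li and Zhang~\cite{LZ18} for evaluating quadratic forms of $L^\dag$ after each edge in turn is weakened. It combines two devices, which they trace to~\cite{DKP17} and~\cite{LSW15}. The first is a halving recursion of Schur complements, in which each level may lose only an inverse logarithmic amount, so that the total loss stays bounded. The second is the Woodbury formula, which writes the effect of reweighting edges on $L^\dag$ as a Gram matrix of potentials. Their recursion is built around a list of queries known in advance. Our construction has similar ingredients but no such list. Our recursion halves a mass placed on the vertices, and gives a factor with polylogarithmic distortion. We then strengthen edges step by step, and the Woodbury terms become the rows of an accurate factor.

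\subsection{Related Works}

For nested finite element meshes, the preconditioner of Bramble, Pasciak and Xu~\cite{BPX90} has the form $Z^\top Z$ with a bounded number of entries per vertex and level. Sch\"afer, Sullivan and Owhadi~\cite{SSO21} proved that Green's matrices of elliptic operators have accurate sparse Cholesky factors, with sparsity exponential in the dimension. These are the closest results we know, and both rely on Euclidean geometry.

For general graphs, Peng and Spielman~\cite{PS14} approximate $L^\dag$ by a chain of sparse matrices whose length is logarithmic in the condition number. Cheng et al.~\cite{CCLPT15} obtain a factor of the inverse as a product of this kind. Sparse Cholesky factorizations~\cite{KLPSS16,KS16} approximate $L$ itself, and their inverses are applied by substitution. Multiplying out any of these representations can give a dense matrix.

Random projections~\cite{SS11} and spectral sketches~\cite{JS18} preserve $d^\top L^\dag d$ with high probability for each fixed $d$, but not for all $d$ at once. Sharper sketches of pairwise resistances are known on expanders~\cite{LS23,DKS23}. Dynamic data structures~\cite{DGGP19,GKPZZ26} address the different problem of answering such queries while the graph changes.

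For congestion and for transportation cost, column-sparse linear approximators are well known~\cite{Rac02,She13,She17}. Our factor is their counterpart for electrical energy, with distortion $1+\eps$. From expander hierarchies~\cite{GRST21} and bottom-up congestion approximators~\cite{LRW25} we borrow the idea that the boundary of one level supplies the vertex weights of the next. We also use recursive spectral partitioning~\cite{KVV04}, a discrete form of the classical Caccioppoli inequality, entrywise sampling~\cite{AM07}, multiplicative weights~\cite{AHK12}, and the localization theorem of Schild, Rao and Srivastava~\cite{SRS18}. The last of these was recently applied to counting spanning trees~\cite{LPY25}.

\subsection{Our Results}

Throughout, $G=(V,E)$ is a connected simple graph with $n\ge2$ vertices, $m$ edges, weights in $[1,U]$, and Laplacian $L$. A \emph{demand} is a vector $d\in\R^V$ whose entries sum to zero. Running times count operations on real numbers, and we treat eigenvector computations as taking polynomial time. The existence statements do not depend on these conventions.

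Our main result concerns the algorithm \textsc{InverseFactor}.

\begin{theorem}\label{thm:main}
Given $G$ and $0<\eps\le1/2$, the algorithm $\textsc{InverseFactor}(G,\eps)$ returns a matrix $Z$, with columns indexed by $V$, such that every demand $d$ satisfies
\[
e^{-\eps}\,d^\top L^\dag d\le\|Zd\|^2\le e^{\eps}\,d^\top L^\dag d .
\]
Every column of $Z$ has at most $s(\eps)=O(\eps^{-10}\log^{51}(nU/\eps))$ nonzero entries. The expected running time is polynomial in $n$, $\log U$ and $1/\eps$.
\end{theorem}

The proof is in Section~\ref{sec:final}. We have not tried to optimize the exponents. The first stage of the algorithm already gives a much sparser factor with polylogarithmic distortion.

\begin{theorem}\label{thm:coarse}
Let $K=\lceil\log_2(n^3U)\rceil+1$. A deterministic polynomial time algorithm returns a matrix $Z_0$, with at most $K^2$ nonzero entries in every column, such that every demand $d$ satisfies
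\[
\kappa^{-1}\,d^\top L^\dag d\le\|Z_0d\|^2\le2K^2\,d^\top L^\dag d,
\qquad\text{where }\kappa=O(K^4\log^2n).
\]
\end{theorem}

The proof is in Section~\ref{sec:coarse}.

Using the columns of $Z$ as labels, we can answer Schur complement queries without knowing them, or their size, in advance.

\begin{theorem}\label{thm:labels}
For $0<\eps,\theta\le1/2$, the following labelings of the vertices exist.
\begin{enumerate}
\item With $\mathrm{poly}(\log(nU)/\eps)$ bits per label: for every $T\subseteq V$, the labels of $T$ determine an $\eps$-spectral approximation of the Schur complement of $L$ onto $T$.
\item With $\mathrm{poly}(\log(nU)/(\eps\theta))$ bits per label: let $G'$ arise from $G$ by inserting or reweighting any number of edges, with no weight falling below $\theta$ times its old value. The list of changes, the labels of their endpoints, and the labels of $u$ and $v$ determine an $\eps$-approximation of the effective resistance between $u$ and $v$ in $G'$.
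\end{enumerate}
Decoding takes time polynomial in the length of the decoder's input.
\end{theorem}

\begin{theorem}\label{thm:dynamic}
Given $Z$ from Theorem~\ref{thm:main}, one can maintain a demand $d$, initially zero, under updates $d\gets d+c(e_u-e_v)$ with $c\in\R$. At any time one can report an $\eps$-approximation of $d^\top L^\dag d$, or any entry of a vector $x$ with $\|x-L^\dag d\|_L\le2\eps\|L^\dag d\|_L$. Each operation takes $O(s(\eps))$ worst-case time, and the guarantees hold against an adaptive adversary.
\end{theorem}

Both theorems are proved in Section~\ref{sec:apps}.

\subsection{Comparison With Other Representations}

Table~\ref{tab:compare} compares Theorem~\ref{thm:main} with earlier representations of nearly linear size. A random projection with $O(\eps^{-2}\log n)$ rows also has short columns, but for large $n$ it maps some nonzero demands to zero. It can be extended to a terminal set of size $k$ by taking about $k\eps^{-2}$ rows. The labels in Theorem~\ref{thm:labels} have no dependence on $k$.

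\begin{table}[ht]
\centering
\caption{Approximations of $L^\dag$ of nearly linear size.}\label{tab:compare}
\begin{tabular}{|l|l|l|l|}
\hline
Source & Graphs & Demands & Form\\\hline
\cite{BPX90,SSO21} & bounded-dimensional geometry & all & two sparse factors\\\hline
\cite{SS11} & all & each fixed one & two thin dense factors\\\hline
\cite{PS14,CCLPT15} & all & all & chain of logarithmic length\\\hline
\cite{KLPSS16,KS16} & all & all & triangular solves\\\hline
Theorem~\ref{thm:main} & all & all & two sparse factors\\\hline
\end{tabular}
\end{table}

The earlier constructions for general graphs run in nearly linear time, whereas ours takes polynomial time. The gain is in the representation, and the number of factors in it cannot be reduced further.

\begin{proposition}\label{prop:one}
Let $G$ be the unweighted path, with $n$ divisible by $8$. Suppose that a symmetric matrix $X$ has at most $sn$ nonzero entries, where $s$ is a positive integer, and that $d^\top L^\dag d\le d^\top Xd\le c\,d^\top L^\dag d$ for all demands $d$. Then $cs\ge n/128$.
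\end{proposition}

The proof is in Appendix~\ref{app:one}.

\subsection{Organization}

Section~\ref{sec:back} fixes notation and states the problems. Section~\ref{sec:cover} turns a clustering of a Schur complement into cutoff functions with disjoint supports. Section~\ref{sec:coarse} stacks these functions into a hierarchy and proves Theorem~\ref{thm:coarse}. Section~\ref{sec:transfer} factors the transfer-current matrix. Section~\ref{sec:main} combines the two constructions and derives the consequences. Section~\ref{sec:conclude} lists open questions.

\section{Background and the Problem}\label{sec:back}

\subsection{Approximation of Scalars and Matrices}

For nonnegative scalars, $a\approx_\eps b$ means $e^{-\eps}a\le b\le e^\eps a$, and we then call $a$ an $\eps$-approximation of $b$. For positive semidefinite matrices we use the same notation with the Loewner order $\preceq$, and speak of an $\eps$-spectral approximation. If $A\approx_\eps B$, then $A^\dag\approx_\eps B^\dag$.

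We write $\|X\|$ for the spectral norm, $\ab(X)$ for the matrix of absolute values of the entries, and $\nnz(X_i)$ for the number of nonzero entries in column $i$. A nonnegative vector $\Lambda\in\R^V$ is identified with the corresponding diagonal matrix. Its total mass is $|\Lambda|=\sum_u\Lambda(u)$.

\subsection{Graphs, Laplacians and Energy}

For an edge $e=\{u,v\}$, let $b_e=e_u-e_v$, with an arbitrary fixed orientation. Then $L=\sum_ew_eb_eb_e^\top$. The \emph{energy} of $g\in\R^V$ is
\[
\En(g)=\|g\|_L^2=g^\top Lg=\sum_{\{u,v\}\in E}w_{uv}(g(u)-g(v))^2 .
\]
For $D\subseteq V$, let $\En_D(g)$ be the same sum restricted to edges with both endpoints in $D$. Products of functions on $V$ are pointwise. Every demand satisfies
\begin{equation}\label{eq:var}
d^\top L^\dag d=\max_g\ \bigl(2d^\top g-\En(g)\bigr).
\end{equation}
For $d=e_u-e_v$, this is the effective resistance between $u$ and $v$.

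\subsection{The Transfer-Current Matrix}

Let $C$ be the matrix with rows $\sqrt{w_e}\,b_e^\top$, so that $L=C^\top C$. The \emph{transfer-current matrix} $\Pi=CL^\dag C^\top$ is an orthogonal projection. We need the following theorem, which holds for arbitrary positive weights.

\begin{fact}[Theorem 1.5 of \cite{SRS18}]\label{fact:local}
The transfer-current matrix of any weighted graph on $n$ vertices satisfies $\|\ab(\Pi)\|=O(\log^2n)$.
\end{fact}

\subsection{Sparse Inverse Factors}

\begin{definition}
A matrix $Z$ is an \emph{$\eps$-inverse factor} of $L$ if $\|Zd\|^2\approx_\eps d^\top L^\dag d$ for every demand $d$. A matrix is \emph{$s$-sparse} if each of its columns has at most $s$ nonzero entries.
\end{definition}

\begin{problem}\label{prob:main}
Given $G$ and $\eps$, find an $s$-sparse $\eps$-inverse factor of $L$ with $s=\mathrm{poly}(\log(nU)/\eps)$.
\end{problem}

We will reduce Problem~\ref{prob:main} to a version on edges, in which additive error is allowed.

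\begin{problem}\label{prob:edge}
Given a connected graph with $N$ edges and $\tau>0$, find a $\mathrm{poly}(\log N/\tau)$-sparse matrix $Y$ with $\|Y^\top Y-\Pi\|\le\tau$.
\end{problem}

\section{Schur Complements and Soft Covers}\label{sec:cover}

This section constructs one level of our hierarchy. Indicator functions of clusters have too much energy to serve as rows of an inverse factor. We therefore cluster a Schur complement of $G$, and replace each indicator by a truncated hitting probability.

\subsection{Preliminaries}

For $T\subseteq V$, the \emph{Schur complement} $\SC(L,T)$ is the matrix on $T$ defined by
\[
g^\top\SC(L,T)\,g=\min\{\En(x): x|_T=g\}.
\]
By~\eqref{eq:var}, $d^\top L^\dag d=d^\top\SC(L,T)^\dag d$ for demands supported on $T$. The definition also shows that changing edges with both endpoints in $T$ changes $L$ and $\SC(L,T)$ by the same matrix.

We use Cheeger's inequality in the following form. Any excess of mass over degree can be viewed as a self-loop.

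\begin{fact}[see \cite{Chu97}]\label{fact:cheeger}
Let $Q_{uv}\ge0$ be symmetric weights on a set $S$. Let $\mu(u)\ge\sum_{v\in S\setminus\{u\}}Q_{uv}$ be positive masses, and let $\bar g_S$ be the $\mu$-weighted mean of $g$ on $S$. For $\beta>0$, either every $g$ satisfies
\begin{equation}\label{eq:gap}
\beta\sum_{u\in S}\mu(u)(g(u)-\bar g_S)^2\le\sum_{\{u,v\}\subseteq S}Q_{uv}(g(u)-g(v))^2,
\end{equation}
or a sweep over an eigenvector finds a nonempty $S'\subset S$ with $\mu(S')\le\mu(S)/2$ and $Q(S',S\setminus S')\le\sqrt{2\beta}\,\mu(S')$. Here $Q(A,B)=\sum_{u\in A,v\in B}Q_{uv}$.
\end{fact}

\subsection{Clustering a Schur Complement}

Fix a positive vector $\Lambda$ and an integer $K\ge2$. Put $\delta=1/K$ and $\mu=\delta\Lambda$. Attach to every vertex $u$ a new pendant terminal by an edge of weight $\mu(u)$. The Schur complement onto the new terminals is
\[
L_Q=\mu-Q,\qquad\text{where } Q=\mu(L+\mu)^{-1}\mu .
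\]
The matrix $L+\mu$ is positive definite with nonpositive off-diagonal entries, so its inverse is entrywise nonnegative. Also $(L+\mu)\one=\mu\one$. Hence $Q$ is symmetric and nonnegative with row sums $\mu(u)$, and $L_Q$ is the Laplacian with weights $Q_{uv}$. Giving each vertex the value of its terminal shows that
\begin{equation}\label{eq:LQ}
g^\top L_Qg\le\En(g).
\end{equation}

Define $\beta$ by $\sqrt{2\beta}=1/(32\log_2n)$. Starting from $V$, split sets by Fact~\ref{fact:cheeger} until each satisfies~\eqref{eq:gap}. Let $\mathcal S$ be the resulting partition. For $S\in\mathcal S$, define
\begin{equation}\label{eq:h}
h_S=(L+\mu)^{-1}\mu\one_S,\qquad D_S=\{u:h_S(u)>1/2\}.
\end{equation}
The functions $h_S$ are nonnegative and sum to $\one$, so the sets $D_S$ are disjoint. Moreover, $\mu(u)h_S(u)=Q(u,S)$.

\begin{lemma}\label{lem:cluster}
The vertices $u$ with $\max_Sh_S(u)<3/4$ have $\Lambda$-mass at most $|\Lambda|/4$. Furthermore, every $g$ satisfies
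\[
\sum_{S\in\mathcal S}\sum_{u\in D_S}\Lambda(u)(g(u)-\bar g_S)^2\le O(K\log^2n)\,\En(g).
\]
\end{lemma}

\begin{proof}
Charge each cut to its lighter side. A vertex $u$ lies on the lighter side at most $\log_2(|\mu|/\mu(u))$ times. So the total $Q$-weight between clusters is at most
\[
\sqrt{2\beta}\sum_u\mu(u)\log_2\frac{|\mu|}{\mu(u)}\le\sqrt{2\beta}\,|\mu|\log_2n=\frac{|\mu|}{32}.
\]
If $S(u)$ is the cluster containing $u$, then $\sum_u\mu(u)(1-h_{S(u)}(u))$ is twice this weight. Markov's inequality gives the first claim.

For $u\in D_S$ we have $\mu(u)\le2Q(u,S)$. Therefore
\[
\mu(u)(g(u)-\bar g_S)^2\le4\sum_{v\in S}Q_{uv}\bigl[(g(u)-g(v))^2+(g(v)-\bar g_S)^2\bigr].
\]
Sum this over $S$ and $u\in D_S$. Each ordered pair $(u,v)$ occurs at most once, so the first terms contribute at most $8g^\top L_Qg$. Since $\sum_uQ_{uv}=\mu(v)$, the second terms contribute at most $(4/\beta)g^\top L_Qg$ by~\eqref{eq:gap}. Now apply~\eqref{eq:LQ} and divide by $\delta$.
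\end{proof}

\subsection{From Clusters to Cutoff Functions}

Write $a_+=\max\{a,0\}$, and let $p_S=(h_S-1/2)_+$. Its support is $D_S$. The next lemma says that multiplying by $p_S$ costs little energy. The small coefficient of its last term will keep losses from compounding across levels.

\begin{lemma}\label{lem:mult}
For every $S\in\mathcal S$ and every $\gamma\in\R^V$,
\[
\En(p_S\gamma)\le\frac14\En_{D_S}(\gamma)+\frac{\delta}{16}\sum_{u\in D_S}\Lambda(u)\gamma(u)^2 .
\]
\end{lemma}

\begin{proof}
Drop the subscript $S$ from $p$ and $h$. Expanding edge by edge gives
\[
\En(p\gamma)=\sum_{\{u,v\}\in E}w_{uv}\,p(u)p(v)(\gamma(u)-\gamma(v))^2+\sum_up(u)\gamma(u)^2(Lp)(u).
\]
Since $0\le p\le1/2$, the first sum is at most $\En_{D_S}(\gamma)/4$. For $u\in D_S$ and any $v$, we have $p(u)-p(v)\le h(u)-h(v)$. Hence
\[
(Lp)(u)\le(Lh)(u)=\mu(u)(\one_S(u)-h(u))\le\delta\Lambda(u)(1-h(u)).
\]
Finally, $(h-1/2)(1-h)\le1/16$.
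\end{proof}

The procedure $\textsc{SoftCover}(G,\Lambda,K)$ computes $\mathcal S$ as above and returns
\[
\phi_S=\min\{1,(8p_S-1)_+\},\qquad
\chi=\sum_S\phi_S,\qquad
\Gamma(u)=\sum_S\sum_{v\sim u}w_{uv}(p_S(u)-p_S(v))^2 .
\]
The functions $\phi_S$ have disjoint supports, so $0\le\chi\le1$. We think of $\Gamma$ as the boundary of the cover. The guarantees of the procedure are collected below.

\begin{lemma}\label{lem:cover}
The output of $\textsc{SoftCover}(G,\Lambda,K)$ has the following properties.
\begin{enumerate}
\item The set $\{u:\chi(u)<1\}$ has $\Lambda$-mass at most $|\Lambda|/4$.
\item If $\psi$ is $\chi$ or any $\phi_S$, then $\sum_{v\sim u}w_{uv}(\psi(u)-\psi(v))^2\le128\,\Gamma(u)$ for all $u$.
\item $\Gamma\preceq2L+\Lambda/(4K)$. In particular, $|\Gamma|\le|\Lambda|/(4K)$.
\item If a nonnegative vector $\Theta$ satisfies $\Theta\preceq2\Lambda+3KL$, then every $g$ satisfies
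\[
\sum_S\sum_{u\in\supp\phi_S}\Theta(u)(g(u)-\bar g_S)^2\le O(K\log^2n)\,\En(g).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\phi_S(u)=1$ whenever $h_S(u)\ge3/4$, so Part 1 follows from Lemma~\ref{lem:cluster}.

For Part 2, note that $\phi_S$ is an $8$-Lipschitz function of $p_S$. Also, at most two of the $\phi_S$ change across any one edge.

For Part 3, fix $\gamma$ and use the identity
\[
\gamma(u)(p_S(u)-p_S(v))=\bigl[(p_S\gamma)(u)-(p_S\gamma)(v)\bigr]-p_S(v)(\gamma(u)-\gamma(v)).
\]
Square it, multiply by $w_{uv}$, and sum over $S$ and over ordered adjacent pairs. Since $\sum_Sp_S(v)^2\le1/4$,
\[
\gamma^\top\Gamma\gamma\le4\sum_S\En(p_S\gamma)+\En(\gamma)\le2\En(\gamma)+\frac\delta4\gamma^\top\Lambda\gamma .
\]
The last step uses Lemma~\ref{lem:mult} and the disjointness of the $D_S$. Taking $\gamma=\one$ bounds $|\Gamma|$.

For Part 4, put $\gamma_S=g-\bar g_S\one$. On $\supp\phi_S$ we have $p_S>1/8$. Thus the term belonging to $S$ is at most
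\[
64\,(p_S\gamma_S)^\top\Theta\,(p_S\gamma_S)
\le64\Bigl[\frac12\sum_{u\in D_S}\Lambda(u)\gamma_S(u)^2+3K\,\En(p_S\gamma_S)\Bigr].
\]
By Lemma~\ref{lem:mult} and $K\delta=1$, this is at most
\[
44\sum_{u\in D_S}\Lambda(u)\gamma_S(u)^2+48K\,\En_{D_S}(g).
\]
Sum over $S$ and apply Lemma~\ref{lem:cluster}.
\end{proof}

\section{Algorithm for a Coarse Inverse Factor}\label{sec:coarse}

From now on, $K=\lceil\log_2(n^3U)\rceil+1$. We construct an auxiliary graph $H$ on $V$ and some new vertices. It will be no stronger than $G$, up to a polylogarithmic factor, and yet it will route every demand cheaply by a sparse linear rule.

\subsection{Building a Hierarchy of Covers}

The vertices of $H$ are called \emph{cells}, and are arranged in levels $0,\dots,K$. Cells on different levels are regarded as distinct. Algorithm~\ref{alg:hier} gives the construction.

\begin{algorithm}[ht]
\caption{$\textsc{Hierarchy}(G)$}\label{alg:hier}
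\KwIn{A graph $G$ with weights in $[1,U]$.}
\KwOut{A graph $H$ with edge weights $\omega_i$, and a function $\varphi_i$ on $V$ for each edge $i$ of $H$.}
The cells of level $0$ are the vertices $u$, with $\phi_u=e_u$. Set $\Lambda_0=0$, and let $\Gamma_0=\Lambda_1$ be the vector of weighted degrees.\;
\For{$k=1$ \KwTo $K-1$}{
 Call $\textsc{SoftCover}(G,\Lambda_k,K)$ to get functions $\phi_S$, $\chi_k$ and $\Gamma_k$. The cells of level $k$ are the clusters $S$ with $\phi_S\ne0$.\;
 Set $\Lambda_{k+1}(u)=\Gamma_k(u)+\Lambda_k(u)$ if $\chi_k(u)<1$, and $\Lambda_{k+1}(u)=\Gamma_k(u)+\Lambda_k(u)/8$ otherwise.\;
}
Level $K$ has a single cell $o$, with $\phi_o=\one$. Set $\Gamma_K=0$.\;
For $0\le k\le K$, set $\Theta_k=\Lambda_k+\sum_{l=k}^K\Gamma_l$.\;
\For{each pair $i=(S,S')$ of cells on levels $k<j$}{
 Set $\varphi_i=\phi_S\,\phi_{S'}\prod_{k<l<j}(1-\chi_l)$.\;
 If $\varphi_i\ne0$, add the edge $i$ to $H$ with weight $\omega_i=128(K+1)\sum_{u\in\supp\varphi_i}\min\{\Theta_k(u),\Theta_j(u)\}$.\;
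}
\end{algorithm}

For $k\ge1$, every entry of $\Lambda_k$ is at least $8^{-K}$. The calls to \textsc{SoftCover} are therefore valid, and $\omega_i\ge8^{-K}$ for all $i$.

We extend each $g\in\R^V$ to a function $\hat g$ on cells. On level $0$ it equals $g$. On a cell $S$ of level $1\le k<K$ it equals the $\Lambda_k$-weighted mean $\bar g_S$. Finally, $\hat g(o)=g(u_0)$ for one fixed vertex $u_0$.

The next lemma shows that the cells of each level control $g$ on the boundaries of all later levels, although they were chosen before those boundaries were known.

\begin{lemma}\label{lem:level}
For every level $k$ and every $g$,
\[
\sum_{S\text{ on level }k}\ \sum_{u\in\supp\phi_S}\Theta_k(u)(g(u)-\hat g(S))^2\le O(K\log^2n)\,\En(g).
\]
\end{lemma}

\begin{proof}
For $k=0$ the left side is zero.

Let $1\le k<K$. Define $\Psi_k=\Lambda_k$ and $\Psi_{l+1}=\Psi_l+\Gamma_l$, so that $\Psi_K=\Theta_k$. By induction, $\Lambda_l\le\Psi_l$ entrywise. Part 3 of Lemma~\ref{lem:cover} then gives
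\[
\Psi_{l+1}\preceq\Bigl(1+\frac1{4K}\Bigr)\Psi_l+2L .
\]
There are fewer than $K$ steps, so $\Theta_k\preceq e^{1/4}(\Lambda_k+2KL)\preceq2\Lambda_k+3KL$. Part 4 of the same lemma now applies.

For $k=K$, Parts 1 and 3 give
\[
|\Lambda_{l+1}|\le\Bigl(\frac14+\frac18+\frac1{4K}\Bigr)|\Lambda_l|\le\frac{|\Lambda_l|}2
\qquad(1\le l<K).
\]
Since $|\Lambda_1|\le n^2U$, we get $|\Theta_K|=|\Lambda_K|\le1/n$. Cauchy--Schwarz along a path gives $(g(u)-g(u_0))^2\le n\,\En(g)$. So the left side is at most $\En(g)$.
\end{proof}

\subsection{Routing Demands Through the Hierarchy}

For an edge $i=(S,S')$ of $H$, put $b_i=e_S-e_{S'}$. We pad demands with zeros on the new cells. The following lemma describes the output of \textsc{Hierarchy}.

\begin{lemma}\label{lem:route}
The graph $H$ is connected, and the following statements hold.
\begin{enumerate}
\item Each $u\in V$ lies in the support of at most $K^2$ of the functions $\varphi_i$. Every demand satisfies $d=\sum_i(\varphi_i^\top d)\,b_i$.
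\item Every demand satisfies $\sum_i(\varphi_i^\top d)^2/\omega_i\le2K^2\,d^\top L^\dag d$.
\item Every $g$ satisfies $\sum_i\omega_i(b_i^\top\hat g)^2\le\kappa\,\En(g)$, where $1\le\kappa=O(K^4\log^2n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Part 1.} On each level, $u$ lies in the support of at most one $\phi_S$. This gives the bound $\binom{K+1}2\le K^2$.

Independently on each level, select the cell $S$ with probability $\phi_S(u)$, and select no cell with the remaining probability. The selected cells, in order of level, form a path from $u$ to $o$. This path uses the edge $i$ with probability exactly $\varphi_i(u)$. Taking expectations,
\[
\sum_i\varphi_i(u)\,b_i=e_u-e_o .
\]
Multiply by $d(u)$ and sum over $u$ to get the identity for $d$. Every cell lies on such a path for some $u$, so $H$ is connected.

\emph{Part 2.} We first show that $\En(\varphi_i)\le\omega_i$. Let $i$ join levels $k<j$. The function $\varphi_i$ is a product of at most $K+1$ factors with values in $[0,1]$, one for each level $l\in[k,j]$. Its change across an edge is at most the sum of the absolute changes of the factors. An edge on which it changes has an endpoint in $\supp\varphi_i$. By Cauchy--Schwarz and Part 2 of Lemma~\ref{lem:cover},
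\[
\En(\varphi_i)\le128(K+1)\sum_{u\in\supp\varphi_i}\sum_{l=k}^j\Gamma_l(u).
\]
Here a factor on level $0$ is covered by the definition of $\Gamma_0$, and the factor on level $K$ is constant.

The inner sum is clearly at most $\Theta_k(u)$. For $u\in\supp\varphi_i$ we have $\chi_l(u)<1$ whenever $k<l<j$, so no mass at $u$ is discarded on those levels. Together with $\Lambda_{k+1}\ge\Gamma_k$, this gives $\Lambda_j(u)\ge\sum_{l=k}^{j-1}\Gamma_l(u)$. Hence the inner sum is also at most $\Theta_j(u)$, and $\En(\varphi_i)\le\omega_i$.

Now let $x=L^\dag d$, and let $E_i$ be the set of edges of $G$ that meet $\supp\varphi_i$. By Cauchy--Schwarz,
\[
(\varphi_i^\top d)^2=(\varphi_i^\top Lx)^2\le\omega_i\sum_{e\in E_i}w_e(b_e^\top x)^2 .
\]
Each edge belongs to at most $2K^2$ of the sets $E_i$, and $\En(x)=d^\top L^\dag d$. Part 2 follows.

\emph{Part 3.} For any $u$, we have $(b_i^\top\hat g)^2\le2(g(u)-\hat g(S))^2+2(g(u)-\hat g(S'))^2$. By the definition of $\omega_i$,
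\[
\omega_i(b_i^\top\hat g)^2\le256(K+1)\sum_{u\in\supp\varphi_i}
\Bigl[\Theta_k(u)(g(u)-\hat g(S))^2+\Theta_j(u)(g(u)-\hat g(S'))^2\Bigr].
\]
Fix $u$ and a cell $S$. At most $K$ edges $i$ incident with $S$ have $\varphi_i(u)>0$, and there are none unless $\phi_S(u)>0$. Summing over $i$ and applying Lemma~\ref{lem:level} to each of the $K+1$ levels gives the bound $O(K^3)\cdot O(K\log^2n)\,\En(g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coarse}]
Let $Z_0$ have rows $\varphi_i^\top/\sqrt{\omega_i}$. The sparsity and the upper bound are Parts 1 and 2 of Lemma~\ref{lem:route}. For the lower bound, take $g=L^\dag d$. Parts 1 and 3 give
\[
d^\top L^\dag d=\sum_i(\varphi_i^\top d)(b_i^\top\hat g)\le\|Z_0d\|\sqrt{\kappa\,d^\top L^\dag d}.
\]
Algorithm~\ref{alg:hier} makes $K-1$ calls to \textsc{SoftCover}. Each inverts one matrix and applies Fact~\ref{fact:cheeger} at most $2n$ times, so the running time is polynomial.
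\end{proof}

\section{Algorithm for Factoring the Transfer-Current Matrix}\label{sec:transfer}

We now solve Problem~\ref{prob:edge}. In this section $L=C^\top C$ is the Laplacian of any connected graph with $N\ge2$ edges and positive weights. We fix $0<\tau\le1/2$ and write $\ell=\log(N/\tau)$.

Since $\Pi=\Pi^\top\Pi$, one could try to sample the entries of $\Pi$ itself. This gives few entries in total. But one edge may interact weakly with very many others, and its column then remains dense. We avoid this by treating important columns first, so that later rows have no need to touch them.

\subsection{Turning Weight Changes Into Rows}

Partition the edges into classes $A_1,\dots,A_q$. Set
\[
\alpha=\frac\tau4,\qquad \xi=\frac{\tau^2}{128q},\qquad J=\Bigl\lceil\frac{\ln(1/\xi)}{\ln(1+\alpha)}\Bigr\rceil .
\]
For $r=1,\dots,q$ in turn, multiply the weights of $A_r$ by $1+\alpha$, and do so $J$ times. Let $L_0=L,L_1,\dots,L_{qJ}$ be the resulting Laplacians. Thus
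\[
L_{t+1}=L_t+\alpha C_t^\top C_t ,
\]
where $C_t$ has one row for each edge of the class being treated at step $t$, scaled by the square root of its current weight.

Define $X_t=\sqrt\alpha\,C_tL_t^\dag C^\top$, and let $X$ be the vertical stack of these blocks. Form $X'$ from $X$ as follows: in each block of class $r$, replace the columns in $A_1\cup\dots\cup A_{r-1}$ by zeros.

\begin{lemma}\label{lem:rows}
We have $\|X^\top X-\Pi\|\le\tau/4$ and $\|X-X'\|\le\tau/8$. Moreover, $\|\ab(X')\|=O(\sqrt{qJ\alpha}\,\log^2N)$.
\end{lemma}

\begin{proof}
All the $L_t$ are invertible on $\one^\perp$. On that space the Woodbury formula gives
\[
L_t^\dag-L_{t+1}^\dag=\alpha L_t^\dag C_t^\top\bigl(I+\alpha C_tL_t^\dag C_t^\top\bigr)^{-1}C_tL_t^\dag .
\]
Since $C_t^\top C_t\preceq L_t$, we have $0\preceq C_tL_t^\dag C_t^\top\preceq I$. With $M_t=CL_t^\dag C^\top$, it follows that
\begin{equation}\label{eq:step}
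M_t-M_{t+1}\preceq X_t^\top X_t\preceq(1+\alpha)(M_t-M_{t+1}).
\end{equation}
Here $M_0=\Pi$. At the end every weight has grown by a factor of at least $1/\xi$, so $0\preceq M_{qJ}\preceq\xi\Pi$. Summing~\eqref{eq:step} gives $(1-\xi)\Pi\preceq X^\top X\preceq(1+\alpha)\Pi$. This proves the first bound.

The columns $A_r$ of $X-X'$ consist of the columns $A_r$ of the blocks $X_t$ with $t\ge rJ$. By~\eqref{eq:step}, their Gram matrix is at most $(1+\alpha)(M_{rJ})_{A_rA_r}$. At step $rJ$ the weights in $A_r$ have already grown by a factor of at least $1/\xi$, so $(M_{rJ})_{A_rA_r}\preceq\xi I$. Adding over the $q$ groups of columns gives $\|X-X'\|^2\le2\xi q=\tau^2/64$.

Finally, weights only increase. So each entry of $X_t$ is at most $\sqrt\alpha$ times the corresponding entry of the transfer-current matrix of $L_t$, in absolute value. Fact~\ref{fact:local} gives $\|\ab(X_t)\|=O(\sqrt\alpha\log^2N)$. The squared norm of a stack is at most the sum of the squared norms of its $qJ$ blocks.
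\end{proof}

\subsection{Sparsity on Average}

We use the following sampling lemma, proved in Appendix~\ref{app:sample}.

\begin{lemma}\label{lem:sample}
Let $X'$ be an $n_1\times n_2$ matrix with $\|\ab(X')\|\le\rho$, where $\rho\ge1$, and let $0<\Delta\le1$. Give each row $a$ a positive cost $\pi_a$ and each column $i$ a positive cost $\pi_i$. Suppose that $\pi_i\le\pi_a$ whenever $X'_{ai}\ne0$. In expected polynomial time, one can find $Y$ with $\|Y-X'\|\le\Delta$ and
\[
\sum_i\pi_i\nnz(Y_i)\le O\bigl(\rho^2\Delta^{-2}\log(n_1+n_2)\bigr)\Bigl(\sum_a\pi_a+\sum_i\pi_i\Bigr).
\]
\end{lemma}

\begin{lemma}\label{lem:average}
There is an expected polynomial time procedure $\textsc{CostFactor}(\pi,\tau)$ that, given positive costs $\pi_i$ on the edges, returns $Y$ with
\[
\|Y^\top Y-\Pi\|\le\tau
\qquad\text{and}\qquad
\sum_i\pi_i\nnz(Y_i)\le\sigma(\tau)\sum_i\pi_i ,
\]
where $\sigma(\tau)=O(\ell^8\tau^{-3})$.
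\end{lemma}

\begin{proof}
Scale the costs to sum to $1$. Replace each $\pi_i$ by the smallest power of two that is at least $\max\{\pi_i,1/N\}$. No cost decreases, the new costs sum to at most $4$, and they take $q\le\log_2N+1$ values.

Let $A_1,\dots,A_q$ be the classes of equal cost, in decreasing order of cost, and form $X'$. Then $J=O(\ell/\tau)$, and Lemma~\ref{lem:rows} gives $\|\ab(X')\|=O(\ell^3)$.

Give each row of $X'$ the cost of the edge it belongs to. Each edge has $J$ rows, so the row costs sum to at most $4J$. A row of class $r$ vanishes on all earlier classes, so Lemma~\ref{lem:sample} applies. With $\Delta=\tau/8$, it returns $Y$ of cost $O(\ell^7\tau^{-2}J)=O(\ell^8\tau^{-3})$.

We have $\|Y-X\|\le\tau/4$ and $\|X\|^2\le9/8$. Hence
\[
\|Y^\top Y-X^\top X\|\le\frac\tau4\Bigl(2\|X\|+\frac\tau4\Bigr)\le\frac{3\tau}4 .
\]
The first bound of Lemma~\ref{lem:rows} finishes the proof.
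\end{proof}

\subsection{Sparsity in Every Column}

To bound every column, we call \textsc{CostFactor} repeatedly. In each round we discard the dense columns and make them more expensive. The pseudocode is Algorithm~\ref{alg:transfer}, and the next lemma states its guarantee.

\begin{algorithm}[ht]
\caption{$\textsc{TransferFactor}(G,\tau)$}\label{alg:transfer}
\KwIn{A connected weighted graph with $N$ edges, and an error $\tau$.}
\KwOut{A sparse matrix $Y$ with $\|Y^\top Y-\Pi\|\le\tau$.}
Set $\zeta=\tau/18$, $R=\lceil\zeta^{-1}\log_2N\rceil$, and $\pi_i=1$ for all edges $i$.\;
\For{$t=1$ \KwTo $R$}{
 $Y^{(t)}\gets\textsc{CostFactor}(\pi,\tau/2)$.\;
 Call a column \emph{bad} if it has more than $\sigma(\tau/2)/\zeta$ nonzero entries. Let $B_t$ be the diagonal indicator matrix of the bad columns.\;
 Double $\pi_i$ for every bad column $i$.\;
}
\Return the vertical stack of the matrices $R^{-1/2}\,Y^{(t)}(I-B_t)$.\;
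\end{algorithm}

\begin{lemma}\label{lem:transfer}
The algorithm $\textsc{TransferFactor}$ returns an $O(\ell^9\tau^{-5})$-sparse matrix $Y$ with $\|Y^\top Y-\Pi\|\le\tau$. Its expected running time is polynomial in $N$ and $1/\tau$.
\end{lemma}

\begin{proof}
Each column has at most $R\,\sigma(\tau/2)/\zeta=O(\ell^9\tau^{-5})$ nonzero entries.

By Markov's inequality, the bad columns of a round carry at most a $\zeta$ fraction of the current cost. The final total cost is therefore at most $N(1+\zeta)^R$. So the number of rounds in which a given column is bad is at most
\[
\log_2N+R\log_2(1+\zeta)\le3\zeta R .
\]
In other words, $\bar B=R^{-1}\sum_tB_t$ satisfies $0\preceq\bar B\preceq3\zeta I$.

By Lemma~\ref{lem:average}, $Y^\top Y$ is within $\tau/2$, in spectral norm, of
\[
\frac1R\sum_t(I-B_t)\Pi(I-B_t)=\Pi-\bar B\Pi-\Pi\bar B+\frac1R\sum_tB_t\Pi B_t .
\]
The last term lies between $0$ and $\bar B$. Thus each of the three error terms has norm at most $3\zeta$, and the total error is at most $\tau/2+9\zeta=\tau$.
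\end{proof}

\section{Algorithm for an $\eps$-Inverse Factor}\label{sec:main}

\subsection{Combining the Two Factors}\label{sec:final}

We add $H$ to $G$ with weights so small that energies on $V$ barely change. Every demand then has a sparse representation as a flow on the new edges, and we can apply \textsc{TransferFactor} to that flow. This is Algorithm~\ref{alg:main}.

\begin{algorithm}[ht]
\caption{$\textsc{InverseFactor}(G,\eps)$}\label{alg:main}
\KwIn{A graph $G$ with weights in $[1,U]$, and an error $\eps$.}
\KwOut{A sparse $\eps$-inverse factor $Z$ of $L$.}
Compute $H$, $\omega_i$ and $\varphi_i$ by $\textsc{Hierarchy}(G)$. Let $Z_0$ have rows $\varphi_i^\top/\sqrt{\omega_i}$.\;
Set $\eta=\eps/(4\kappa)$ and $\tau=\eps\eta/(8K^2)$, with $\kappa$ as in Lemma~\ref{lem:route}.\;
Let $\hat G$ consist of $G$ and the edges $i$ of $H$, the latter with weights $\eta\omega_i$.\;
$Y\gets\textsc{TransferFactor}(\hat G,\tau)$. Let $Y_H$ be its columns indexed by the edges of $H$.\;
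\Return $Z=\eta^{-1/2}\,Y_HZ_0$.\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The graph $\hat G$ is connected. Let $\hat L=\hat C^\top\hat C$ be its Laplacian and $\hat\Pi$ its transfer-current matrix. Fix a demand $d$ on $V$, and put $P=d^\top L^\dag d$.

Every extension of $g\in\R^V$ to $\hat G$ has energy at least $\En(g)$. By Part 3 of Lemma~\ref{lem:route}, the extension $\hat g$ has energy at most $(1+\eps/4)\En(g)$. Applying~\eqref{eq:var} in both graphs gives
\begin{equation}\label{eq:hat}
(1-\eps/4)P\le d^\top\hat L^\dag d\le P .
\end{equation}

Let $z$ equal $\eta^{-1/2}Z_0d$ on the edges of $H$, and zero on the edges of $G$. Then $Zd=Yz$. By Part 1 of Lemma~\ref{lem:route},
\[
\hat C^\top z=\sum_i(\varphi_i^\top d)\,b_i=d ,
\]
so $z^\top\hat\Pi z=d^\top\hat L^\dag d$. Part 2 gives $\|z\|^2\le2K^2P/\eta$. By Lemma~\ref{lem:transfer},
\[
\bigl|\,\|Zd\|^2-d^\top\hat L^\dag d\,\bigr|\le\tau\|z\|^2\le\eps P/4 .
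\]
With~\eqref{eq:hat}, this yields $(1-\eps/2)P\le\|Zd\|^2\le(1+\eps/4)P$, which implies the claimed bounds. No probability is involved, so they hold for all demands at once.

Put $\lambda=\log(nU/\eps)$. The graph $\hat G$ has $N\le m+nK^2$ edges, and $1/\tau=O(\eps^{-2}\lambda^8)$. Hence $\ell=O(\lambda)$, and $Y$ is $O(\eps^{-10}\lambda^{49})$-sparse. Each column of $Z$ is a combination of at most $K^2$ columns of $Y$, which gives the bound on $s(\eps)$. The running time follows from Theorem~\ref{thm:coarse} and Lemma~\ref{lem:transfer}.
\end{proof}

\subsection{Labels and Changing Demands}\label{sec:apps}

\begin{proof}[Proof of Theorem~\ref{thm:labels}]
Compute $Z$ with error $\eps/2$, let $s=s(\eps/2)$, and delete the zero rows. Round each nonzero entry to a multiple of $\eps/(16n\sqrt{sU})$. Since $L\preceq nU\cdot I$, every demand has $\|d\|^2\le nU\,d^\top L^\dag d$. So rounding changes $\|Zd\|$ by at most $(\eps/16)\sqrt{d^\top L^\dag d}$, and the rounded matrix is an $\eps$-inverse factor.

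Because $\|Y\|\le2$, $0\le\varphi_i\le1$ and $\omega_i\ge8^{-K}$, the entries of $Z$ are bounded by $\mathrm{poly}(nU/\eps)$. An entry and its row index thus take $O(\log(nU/\eps))$ bits. The label of $u$ is the list of nonzero entries in its column.

For Part 1, let $P_T$ be the projection of $\R^T$ orthogonal to the constants. The labels of $T$ determine the columns $Z_T$, and
\[
P_TZ_T^\top Z_TP_T\approx_\eps\SC(L,T)^\dag .
\]
The decoder returns the pseudoinverse of the left side.

For Part 2, use labels with error $\eps\theta/4$. Let $T$ contain $u$, $v$ and the endpoints of all changes, and let $L'$ be the Laplacian of $G'$. Write $F=\SC(L,T)$ and $F'=\SC(L',T)$. As in~\cite{LZ18}, the changes commute with the Schur complement, so $F'=F+(L'-L)_{TT}$. Also $L'\succeq\theta L$, which gives $F'\succeq\theta F$.

Part 1 provides $\tilde F$ with $\pm(\tilde F-F)\preceq(\eps\theta/2)F\preceq(\eps/2)F'$. Therefore
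\[
\tilde F+(L'-L)_{TT}\approx_\eps F' .
\]
The decoder evaluates the quadratic form of the pseudoinverse of this matrix at $e_u-e_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
Store $y=Zd$ and $\|y\|^2$. An update changes at most $2s(\eps)$ entries of $y$. Let $x=Z^\top y$. Any entry of $x$ can be computed from one column of $Z$.

On $\one^\perp$, the eigenvalues of $L^{1/2}Z^\top ZL^{1/2}$ lie in $[e^{-\eps},e^\eps]$. This matrix maps $L^{1/2}L^\dag d$ to $L^{1/2}x$, so
\[
\|x-L^\dag d\|_L\le(e^\eps-1)\|L^\dag d\|_L\le2\eps\|L^\dag d\|_L .
\]
Both guarantees hold for every demand, however it was chosen.
\end{proof}

Taking $\eps=1/4$ in the last inequality shows that the iteration $x\gets x+Z^\top Z(d-Lx)$ halves the error in each round. Once $Z$ is known, each bit of accuracy in a Laplacian system therefore costs three sparse matrix-vector products.

\section{Conclusion and Future Work}\label{sec:conclude}

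We have shown that the pseudoinverse of every graph Laplacian is spectrally close to a Gram matrix of vectors with polylogarithmically many nonzero entries each. A halving recursion of Schur complements gives such vectors with polylogarithmic distortion. Strengthening edges in a suitable order then reduces the distortion to $1+\eps$.

Three questions remain. First, we do not know how to construct the factor in nearly linear time. The main obstacle is sampling the entries of $X'$ without forming it. Second, the exponents in Theorem~\ref{thm:main} are large, and it is natural to ask whether $\eps^{-2}\,\mathrm{polylog}(nU)$ entries per column suffice. Third, the labels in Theorem~\ref{thm:labels} grow with $1/\theta$, so they do not handle complete deletions. It would be interesting to find polylogarithmic labels for effective resistances under any number of edge failures.

\appendix

\section{Sampling the Entries of a Matrix}\label{app:sample}

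We use the matrix Bernstein inequality~\cite[Theorem 1.6]{Tro12}. Let $W_k$ be independent $n_1\times n_2$ random matrices with mean zero and norm at most $h$. Suppose that $\|\sum_k\mathbb E W_kW_k^\top\|$ and $\|\sum_k\mathbb E W_k^\top W_k\|$ are both at most $\nu$. Then
\[
\Pr\Bigl[\Bigl\|\sum_kW_k\Bigr\|\ge\Delta\Bigr]\le(n_1+n_2)\exp\Bigl(-\frac{\Delta^2/2}{\nu+h\Delta/3}\Bigr).
\]

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Let $A=\ab(X')$ and $F=\left(\begin{smallmatrix}0&A\\A^\top&0\end{smallmatrix}\right)$. The vector $v=\sum_{k\ge0}(F/2\rho)^k\one$ is positive, and $Fv=2\rho(v-\one)\le2\rho v$ entrywise. Splitting $v$ into its row part $x$ and column part $y$, we get
\begin{equation}\label{eq:perron}
\sum_iA_{ai}\frac{y_i}{x_a}\le2\rho\quad\text{for all }a,
\qquad
\sum_aA_{ai}\frac{x_a}{y_i}\le2\rho\quad\text{for all }i .
\end{equation}

Let $\gamma=c\rho\Delta^{-2}\log(n_1+n_2)$, for a large constant $c$. Keep each nonzero entry independently with probability
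\[
p_{ai}=\min\Bigl\{1,\ \gamma A_{ai}\Bigl(\frac{x_a}{y_i}+\frac{y_i}{x_a}\Bigr)\Bigr\},
\]
and divide it by $p_{ai}$ if it is kept. Call the result $Y$.

An entry with $p_{ai}=1$ has no error. Any other entry has error at most $A_{ai}/p_{ai}\le1/\gamma$, and variance at most
\[
\frac{A_{ai}^2}{p_{ai}}\le\frac{A_{ai}}\gamma\min\Bigl\{\frac{x_a}{y_i},\frac{y_i}{x_a}\Bigr\}.
\]
The two variance matrices in Bernstein's inequality are diagonal, and their entries are the row sums and column sums of these variances. By~\eqref{eq:perron}, we may take $\nu=2\rho/\gamma$ and $h=1/\gamma$. Hence $\|Y-X'\|\le\Delta$ with probability at least $3/4$.

Using $\pi_i\le\pi_a$ on the support of $A$, and then~\eqref{eq:perron}, the expected cost is
\[
\sum_{a,i}\pi_ip_{ai}
\le\gamma\sum_i\pi_i\sum_aA_{ai}\frac{x_a}{y_i}+\gamma\sum_a\pi_a\sum_iA_{ai}\frac{y_i}{x_a}
\le2\gamma\rho\Bigl(\sum_i\pi_i+\sum_a\pi_a\Bigr).
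\]
With probability at least $3/4$, the cost is at most four times this bound. Both events can be checked in polynomial time, and we resample until both hold.
\end{proof}

\section{A Single Sparse Matrix Is Not Enough}\label{app:one}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Since $c\ge1$, we may assume that $s\le n/128$. Number the vertices $1,\dots,n$ along the path. Choose $u$ from the first quarter, $u'$ from the last quarter, and $a,a'$ from $\{1,\dots,16s\}$, all uniformly and independently. Put $v=u+a$ and $v'=u'-a'$.

Each of $X_{uv}$ and $X_{u'v'}$ is nonzero with probability at most $sn/(16s\cdot n/4)=1/4$. Each of $X_{uu'}$ and $X_{vv'}$ is nonzero with probability at most $sn/(n/4)^2\le1/8$. So there is a choice for which all four entries vanish.

Write $r(i,j)=(e_i-e_j)^\top X(e_i-e_j)$. For this choice,
\[
r(u,v)+r(u',v')=X_{uu}+X_{vv}+X_{u'u'}+X_{v'v'}=r(u,u')+r(v,v').
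\]
The effective resistance between $i$ and $j$ on the path is $|i-j|$. Thus the left side is at most $32cs$, and the right side is at least $n/2+n/4$. This gives $cs\ge3n/128$.
\end{proof}

\end{document}
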